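\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}

\title[The first eigenvalue in large genus]{An elementary sharp bound for the first eigenvalue of surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda_1(g)$ be the supremum of $\lambda_1(ds^2)\Area(ds^2)$ over the Riemannian metrics $ds^2$ on a closed orientable surface of genus $g$. Improving on the Yang--Yau inequality, Ros showed that the upper limit of $\Lambda_1(g)/g$ is at most $4(3-\sqrt5)\pi\approx 3.056\pi$. We give a short proof of this result, based on uniformization and on averaging radial test functions. The proof yields the optimal constant:
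\[
\limsup_{g\to\infty}\frac1g\,\Lambda_1(g)\le \pi .
\]
\end{abstract}

\maketitle

\section{Introduction}

Consider a closed connected orientable surface $\Sigma$ of genus $g$. Given a Riemannian metric $ds^2$ on $\Sigma$, let $\lambda_1(ds^2)$ be the smallest positive eigenvalue of its Laplacian. We are interested in the topological invariant
\[
\Lambda_1(g)=\sup_{ds^2}\ \lambda_1(ds^2)\Area(ds^2).
\]
It is finite by the inequality of Yang and Yau \cite{yy}, $\Lambda_1(g)\le 8\pi\lfloor (g+3)/2\rfloor$. Its values for $g=0,1,2$ are $8\pi$, $8\pi^2/\sqrt3$ and $16\pi$, by Hersch \cite{hersch}, Nadirashvili \cite{nadir} and Nayatani and Shoda \cite{nayatani}, respectively.

For large genus, the Yang--Yau inequality bounds the upper limit of $\Lambda_1(g)/g$ by $4\pi$. Karpukhin and Vinokurov \cite{kv}, extending a construction of Ros \cite{ros3} in genus three, lowered this to about $3.416\pi$. Then Ros \cite{ros} proved
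\begin{equation}\label{ros}
\limsup_{g\to\infty}\frac1g\,\Lambda_1(g)\le 4(3-\sqrt5)\pi\approx3.056\pi,
\end{equation}
which, to our knowledge, is the best bound in the literature. The proofs in \cite{kv,ros} develop the method of Bourguignon, Li and Yau \cite{bly} and have three steps. Brill--Noether theory supplies a holomorphic curve of low degree in a complex projective space. The curve and its tangent lines define a map into a sphere, whose energy is computed from the extrinsic geometry of the curve. Finally, a topological degree argument moves the center of mass of this map to the center of the sphere.

In this paper we prove \eqref{ros} without any of these steps, and with a better constant, see Theorems \ref{finite} and \ref{asymptotic}:
\begin{quote}
{\it For every $g\ge2$ and every $R>0$,
\[
\Lambda_1(g)\le \pi(g-1)\Big(1+\frac{4\pi^2}{R^2}\Big)+5000\,e^{4R}.
\]
Consequently, $\limsup_{g\to\infty}\Lambda_1(g)/g\le\pi$.}
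\end{quote}
The constant $\pi$ is optimal, by the hyperbolic surfaces of Hide and Magee \cite{hide}. Our inequality is meant for large $g$; in low genus the explicit bounds of \cite{yy,kv,ros} are much better.

The idea is the following. Use the hyperbolic metric conformal to $ds^2$, and regard $ds^2$ only as a probability measure $\mu$. To each $y\in\Sigma$ we attach a function $u_y$, supported in the hyperbolic ball of center $y$ and radius $R$, with energy at most $\frac14+\frac{\pi^2}{R^2}$. Since $u_y(x)=u_x(y)$, the average over $y$ of $\int u_y^2\,d\mu$ is the same for all $\mu$. The functions $u_y$ need no balancing, because a large first eigenvalue forces every ball of radius $R$ to have small mass (Proposition \ref{mass}).

The ingredients have a history. Radial functions on hyperbolic discs are the tool of Huber \cite{huber} and Cheng \cite{cheng} for metrics of curvature $-1$. We transfer them to $\Sigma$ by the push-down of Ballmann, Matthiesen and Polymerakis \cite{bmp}. Proposition \ref{mass} is a simple instance of the covering and cut-off method of Korevaar \cite{korevaar} and Grigor'yan, Netrusov and Yau \cite{gny}, which Hassannezhad \cite{hass} applied to the conformal hyperbolic metric to bound all the eigenvalues, with non-sharp constants. Averaging over the center has a counterpart for weighted graphs in Srivastava and Trevisan \cite{st}. Our contribution is to combine these devices so that nothing is lost in the leading term. All that is needed for the upper bound is proved below, except for the uniformization theorem, the Gauss--Bonnet formula and the variational characterization of $\lambda_1$.

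\section{Preliminaries}

\subsection{The conformal hyperbolic metric}

Fix a metric $ds^2$ on a surface $\Sigma$ of genus $g\ge2$. Put $\bar\lambda=\lambda_1(ds^2)\Area(ds^2)$, and let $\mu$ be the Riemannian measure of $ds^2$ divided by $\Area(ds^2)$, so that $\mu(\Sigma)=1$.

By uniformization, $ds^2$ is conformal to a metric of curvature $-1$, for which $\Sigma=\Gamma\backslash\HH$. From now on, distances, gradients, the open balls $B(y,r)$ and the measure $d\Sigma$ refer to this hyperbolic metric. Its total area is $4\pi(g-1)$. The ball $B(y,r)$ is the projection of a disc of radius $r$ in $\HH$. The area $V(r)=4\pi\sinh^2(r/2)$ of that disc satisfies
\begin{equation}\label{volume}
\pi r^2\le V(r)\le \pi r^2e^{r},
\end{equation}
because $t\le\sinh t\le te^t$ for $t\geq 0$.

The Dirichlet integral is conformally invariant, so the variational characterization of $\lambda_1(ds^2)$ says that every Lipschitz function $u$ satisfies
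\[
\bar\lambda\,\Big\{\int_\Sigma u^2d\mu-\Big(\int_\Sigma u\,d\mu\Big)^2\Big\}\le\int_\Sigma|\nabla u|^2d\Sigma .
\]
Define
\[
m(r)=\sup_{y\in\Sigma}\mu\big(B(y,r)\big)\in[0,1].
\]
If $u$ vanishes outside a ball of radius $r$, then $(\int u\,d\mu)^2\le m(r)\int u^2d\mu$ by the Cauchy--Schwarz inequality, and therefore
\begin{equation}\label{test}
\bar\lambda\,\big(1-m(r)\big)\int_\Sigma u^2d\mu\le\int_\Sigma|\nabla u|^2d\Sigma .
\end{equation}

\subsection{Radial test functions}

The next lemma holds with no assumption on the injectivity radius.

\begin{lemma}\label{radial}
Let $R>0$ and $\kappa=\frac14+\frac{\pi^2}{R^2}$. There is a continuous symmetric function $(x,y)\mapsto u_y(x)=u_x(y)$ on $\Sigma\times\Sigma$ such that each $u_y$ is Lipschitz, vanishes outside $B(y,R)$, and satisfies
\[
\int_\Sigma u_y^2\,d\Sigma=1,\qquad \int_\Sigma|\nabla u_y|^2\,d\Sigma\le\kappa .
\]
\end{lemma}

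\begin{proof}
Let $\psi(t)=c\,e^{-t/2}\sin(\pi t/R)$ for $0\le t\le R$ and $\psi(t)=0$ for $t\geq R$, where $c>0$ is chosen so that $2\pi\int_0^R\psi^2\sinh t\,dt=1$. On $[0,R]$ we have $\psi''+\psi'+\kappa\psi=0$, and $\psi$ vanishes at both ends. Two integrations by parts give
\begin{align*}
\int_0^R(\psi')^2\sinh t\,dt
&=\kappa\int_0^R\psi^2\sinh t\,dt-\int_0^R\psi\psi'e^{-t}dt\\
&=\kappa\int_0^R\psi^2\sinh t\,dt-\frac12\int_0^R\psi^2e^{-t}dt\ \le\ \frac{\kappa}{2\pi}.
\end{align*}

Given $x,y\in\Sigma$ with lifts $\tilde x,\tilde y\in\HH$, set
\[
u_y(x)=\Big(\sum_{\gamma\in\Gamma}f_\gamma(\tilde x)^2\Big)^{1/2},\qquad f_\gamma=\psi\big(\dist(\,\cdot\,,\gamma\tilde y)\big).
\]
The sum is locally finite and independent of the lifts, and it vanishes if $\dist(x,y)\ge R$. It is symmetric in $x$ and $y$, since $\dist(\tilde x,\gamma\tilde y)=\dist(\tilde y,\gamma^{-1}\tilde x)$. Locally, $u_y$ is the Euclidean norm of a finite vector $(f_\gamma)$ of Lipschitz functions. As the norm is $1$-Lipschitz, $u_y$ is Lipschitz and $|\nabla u_y|^2\le\sum_\gamma|\nabla f_\gamma|^2$ almost everywhere. Integrate over a fundamental domain of $\Gamma$. Its translates tile $\HH$, so in polar coordinates about $\tilde y$ we obtain
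\begin{gather*}
\int_\Sigma u_y^2\,d\Sigma=2\pi\int_0^R\psi^2\sinh t\,dt=1,\\
\int_\Sigma|\nabla u_y|^2d\Sigma\le2\pi\int_0^R(\psi')^2\sinh t\,dt\le\kappa. \qedhere
\end{gather*}
\end{proof}

\section{The mass of the balls}

To use \eqref{test} we have to control the term $\bar\lambda\,m(R)$. The point is that the bound does not depend on the genus.

\begin{proposition}\label{mass}
For every $R>0$ we have $\bar\lambda\,m(R)\le5000\,e^{4R}$.
\end{proposition}

\begin{proof}
We start with two estimates valid for all $r>0$. The function $u=\min\{1,(2-\dist(y,\cdot)/r)_+\}$ equals $1$ on $B(y,r)$ and vanishes outside $B(y,2r)$. Its energy is at most $V(2r)/r^2\le4\pi e^{2r}$. Applying \eqref{test} and taking the supremum over $y$, we get
\begin{equation}\label{cutoff}
\bar\lambda\,\big(1-m(2r)\big)\,m(r)\le4\pi e^{2r}.
\end{equation}

Next, in a disc of radius $4r$ in $\HH$, take a maximal set of points at mutual distances $\ge r$. The discs of radius $r/2$ about these points are disjoint and lie in a disc of radius $9r/2$. By \eqref{volume}, there are at most $V(9r/2)/V(r/2)\le81e^{9r/2}$ of them. By maximality, the discs of radius $r$ about these points cover the original disc. Projecting to $\Sigma$, we get
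\begin{equation}\label{cover}
m(4r)\le81e^{9r/2}\,m(r).
\end{equation}

Since $\mu$ has bounded density, $m(r)\to0$ as $r\to0$. Let $r$ be the largest of the numbers $R,R/2,R/4,\dots$ for which $m(2r)\le\frac12$. By \eqref{cutoff},
\[
\bar\lambda\,m(r)\le8\pi e^{2r}.
\]
If $r=R$, we are done. Otherwise $r\le R/2$, and $m(4r)>\frac12$ by the choice of $r$. Hence $m(R)\le1<2m(4r)$, and \eqref{cover} gives
\[
\bar\lambda\,m(R)\le162\,e^{9r/2}\,\bar\lambda\,m(r)\le1296\pi\,e^{13r/2}\le5000\,e^{4R}. \qedhere
\]
\end{proof}

\section{Upper bounds for the first eigenvalue}

We now average over the center of the test function.

\begin{theorem}\label{finite}
For every $g\ge2$ and every $R>0$,
\[
\Lambda_1(g)\le\pi(g-1)\Big(1+\frac{4\pi^2}{R^2}\Big)+5000\,e^{4R}.
\]
\end{theorem}

\begin{proof}
Let $ds^2$ be any metric on $\Sigma$. By \eqref{test} and Lemma \ref{radial},
\[
\bar\lambda\,\big(1-m(R)\big)\int_\Sigma u_y^2\,d\mu\le\kappa\qquad\text{for all }y\in\Sigma .
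\]
Integrate this with respect to $d\Sigma(y)$. By Fubini's theorem and the symmetry $u_y(x)=u_x(y)$,
\[
\int_\Sigma\int_\Sigma u_y(x)^2\,d\mu(x)\,d\Sigma(y)=\int_\Sigma\Big(\int_\Sigma u_x^2\,d\Sigma\Big)d\mu(x)=1 .
\]
Thus $\bar\lambda\le4\pi(g-1)\kappa+\bar\lambda\,m(R)$, and Proposition \ref{mass} finishes the proof.
\end{proof}

\begin{theorem}\label{asymptotic}
As $g\to\infty$ we have $\Lambda_1(g)\le\pi g+O(g/\log^2g)$. In particular,
\[
\limsup_{g\to\infty}\frac1g\,\Lambda_1(g)\le\pi<4(3-\sqrt5)\pi .
\]
\end{theorem}

\begin{proof}
Take $R=\frac15\log g$ in Theorem \ref{finite}. This gives
\[
\Lambda_1(g)\le\pi g+\frac{100\pi^3g}{\log^2g}+5000\,g^{4/5}. \qedhere
\]
\end{proof}

We finish by comparing with hyperbolic metrics, for which $\lambda_1\Area=4\pi(g-1)\lambda_1$. Hide and Magee \cite{hide} constructed a sequence of closed orientable hyperbolic surfaces with genus tending to infinity and $\lambda_1\to\frac14$. Hence the upper limit in Theorem \ref{asymptotic} is exactly $\pi$. Anantharaman and Monk \cite{am} proved that, for each $\varepsilon>0$, the Weil--Petersson probability that a closed hyperbolic surface of genus $g$ has $\lambda_1\ge\frac14-\varepsilon$ tends to $1$ as $g\to\infty$; see also the survey of Petri \cite{petri}. So such surfaces exist in every sufficiently large genus. Together with Theorem \ref{asymptotic}, their result shows that hyperbolic metrics are asymptotically optimal among all Riemannian metrics.

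\begin{corollary}
$\displaystyle\lim_{g\to\infty}\frac1g\,\Lambda_1(g)=\pi$.
\end{corollary}

\end{document}
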